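\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\PP{{\mathbb P}}
\def\DD{{\mathcal D}}
\def\OO{{\mathcal O}}
\def\uu{{\mathbf u}}
\def\UU{{\mathbf U}}
\def\sX{{\mathsf X}}
\def\sE{{\mathsf E}}
\def\sm{{\mathsf m}}
\def\d{\,{\rm d}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Damped water waves with arbitrary vorticity]
{Global regularity of damped gravity-capillary water waves with arbitrary vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
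We prove global regularity for large rotational solutions of the two-dimensional periodic free-boundary Euler equations with gravity and surface tension, when a feedback pressure acts on an arbitrarily small part of the free surface. There is no dissipation inside the fluid, and the vorticity does not decay. Every smooth flow in a flat channel generates a global smooth solution once the Froude number is small enough, the surface tension and the feedback being fixed. For arbitrary gravity, no singularity forms while the surface elevation stays small in $L^2$. Consequently, small perturbations of any Couette flow are global, and they are damped exponentially down to the size of the vorticity perturbation. The main step is a smoothing estimate for the free surface which is uniform in time and in gravity, and which uses only the supremum of the vorticity.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
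\tableofcontents

\section{Introduction}

This paper concerns an ideal fluid in the periodic layer
\[
\DD_\eta=\{(x,y):x\in\T,\ -h<y<\eta(t,x)\},\qquad \T=\R/(2\pi\mathbb Z),
\]
which moves under gravity, surface tension and the external pressure $P_{\rm ext}=\chi\eta_t$. The velocity $\uu=(u,v)$ and the pressure $P$ satisfy
\begin{equation}\label{Euler}
\begin{cases}
\uu_t+\uu\cdot\nabla\uu+\nabla(P+gy)=0,\quad \dv\uu=0&\text{in }\DD_\eta,\\
\eta_t=v-u\eta_x,\quad P=\chi\eta_t-\kappa H(\eta)&\text{on }y=\eta,\\
v=0&\text{on }y=-h.
\end{cases}
\end{equation}
Here $g,\kappa,h>0$, the curvature is $H(\eta)=\partial_x(\eta_x/\sqrt{1+\eta_x^2})$, and $\chi\in C^\infty(\T)$ is any nonnegative function which is not identically zero. No structure is imposed on the vorticity $\omega=v_x-u_y$.

In a fixed planar domain, smooth Euler flows are global \cite{Wol,Yud}, because the conserved quantity $\|\omega\|_{L^\infty}$ almost controls the Lipschitz norm of the velocity. The gradient of the vorticity grows at most double exponentially, and this rate is attained \cite{KS}. With a free surface and $\chi=0$, the problem is locally well posed \cite{CS,SZ}, but the surface may intersect itself in finite time \cite{CCFGG}. The continuation criteria in \cite{IPTT,LZ,HaoLY} require bounds on the free surface which no conservation law provides.

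Global solutions are known for small, spatially decaying, irrotational data; see for instance \cite{AD,IP,DIPP}. They rely on dispersion, which does not act on the vorticity. For rotational waves there are an almost global result for constant vorticity \cite{BMM}, a lifespan bound for small vorticity in three dimensions \cite{GP}, and a global result for two point vortices retreating from the surface \cite{SSW}. Lian \cite{Lian} obtained small global solutions with a friction term in the whole fluid, which makes the vorticity decay. Without friction, Hu, Luo and Yao \cite{HLY} found small data for which $\nabla\omega$ grows double exponentially as long as the solution exists; see also \cite{Tu}. Thus one cannot expect a rotational solution to remain small in a norm in which the problem is classically well posed.

The pressure $\chi\eta_t$ models the absorbing zone of a wave tank. Alazard \cite{A17} showed that it makes the energy of irrotational waves decay exponentially, as long as the solution is regular and obeys certain geometric bounds. Related work treats gravity waves \cite{A18}, linear models \cite{AMW}, the local Cauchy problem with damping \cite{Moon} and controllability \cite{ABH,Zhu}. Our starting point is the paper of Ding and Zhao \cite{DZ}, who extended the result of \cite{A17} to the Couette flow $(-\gamma y,0)$. They assume that $\omega\equiv\gamma$, that $\chi$ has a special form tied to $g$ and $\kappa$, and that the solution exists and stays small in Sobolev norms.

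We show that this feedback yields global regularity for flows with arbitrary vorticity, although it has no effect on the transport of $\omega$. The precise statements are Theorems~\ref{Thm-main}, \ref{Thm-criterion} and \ref{Thm-Couette}. They may be summarized as follows.
\begin{itemize}
\item \emph{Large flows.} Fix $\kappa,h,\chi$ and any smooth divergence-free field $\uu_0$ tangent to the boundary of the flat channel. If $g\ge g_0$, the solution with datum $(0,\uu_0)$ is smooth for all time, and $\eta=O(1/g)$ uniformly in time. The threshold $g_0$ depends on $\uu_0$ only through its circulation and $\|\omega_0\|_{L^\infty}$. The flow need not be close to a steady state.
\vspace{1mm}
\item \emph{No singularity at small amplitude.} For every $g>0$, a solution stays smooth as long as $\|\eta\|_{L^2}$ is below a threshold determined by the size of the datum.
\vspace{1mm}
\item \emph{Couette flow with general perturbations.} For every $g$, $\gamma$ and $\chi$, small perturbations are global, and their energy norm decays exponentially up to an error $C\|\omega_0-\gamma\|_{L^2}$.
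\end{itemize}
We know of no earlier global regularity theorem for large rotational data in an inviscid free-surface problem without interior dissipation. The assumptions $\kappa>0$ and $\chi\not\equiv0$ are essential to the proof, and we claim nothing about the undamped problem.

The proof rests on a separation of speeds. A surface wave of frequency $\xi$ travels with speed at least of order $\xi^{1/2}$, so it soon meets the absorbing zone. This gives a global smoothing effect. The vorticity forces the surface through a term which has less than one derivative when $\omega$ is only bounded, and smoothing alone then falls short of a log-Lipschitz velocity. However, this term is carried by the fluid at bounded speed, so it does not resonate with short waves. A normal form gains the missing regularity. The estimate for the surface then closes without any bound on $\nabla\omega$.

Several tools are borrowed. The paradifferential reduction and the local gain of $1/4$ derivative come from Alazard, Burq and Zuily \cite{ABZ}. The exponential multiplier goes back to Doi \cite{Doi}, and ours is built on a primitive of $1-\chi/\langle\chi\rangle$, as in \cite{A17,DZ}. Global smoothing by localized damping was used for the Benjamin--Ono equation in \cite{LLR}. We also use the splitting of the pressure in \cite{SZ}, normal forms in the sense of \cite{Sh}, the smoothing of Cauchy kernels in \cite{BHL}, and harmonic test functions as in \cite{AFM}. The treatment of large $g$ follows the averaging method of \cite{Scho}, which was combined with viscous smoothing for rotating fluids in \cite{BMN}.

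Section~\ref{S2} reduces \eqref{Euler} to a wave equation coupled with a transport equation. Section~\ref{S3} proves the linear smoothing estimate. Section~\ref{S4} constructs solutions and derives the bound that uses only $\|\omega\|_{L^\infty}$. Section~\ref{S5} controls the low frequencies and proves the theorems.

\section{Governing equations and elliptic estimates}\label{S2}

\subsection{Formulation of the model}

We write $\langle f\rangle$ for the mean on $\T$, $\|\cdot\|_\sigma$ for the norm of $H^\sigma(\T)$, and $H^\sigma_0$ for the zero-mean subspace, on which $\|f\|_\sigma=\||D|^\sigma f\|_{L^2}$ with $D=-i\partial_x$. The Zygmund spaces are denoted by $C^\rho_*$. The quantities $\kappa,h,\chi$ and a number $s>5/2$ are fixed, and all constants may depend on them. We set
\[
r_1=\min\{s+\tfrac12,\tfrac{25}8\},\qquad r_0=\tfrac12(3+r_1)=3+\alpha,
\]
so that $0<\alpha\le1/16$. The surface is measured by
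\begin{equation}\label{norm}
[\eta]_r=\|\eta\|_r+g\|\eta\|_{r-2}+\|\eta_t\|_{r-3/2}+\sqrt g\,\|\eta_t\|_{r-5/2}.
\end{equation}
For fixed $g$, this is equivalent to $\|\eta\|_r+\|\eta_t\|_{r-3/2}$.

\begin{definition}
A smooth datum consists of a zero-mean $\eta_0\in C^\infty(\T)$ with $\eta_0>-h$ and a divergence-free field $\uu_0\in C^\infty(\overline{\DD_{\eta_0}})$ tangent to the bed. It has size at most $M$ if
\[
[\eta(0)]_{s+1/2}+\|\omega_0\|_{L^\infty}+|\Gamma|\le M,\qquad \Gamma=\int_\T u_0(x,-h)\d x,
\]
where $\eta_t(0)$ is given by the kinematic condition. A solution is smooth if $\eta>-h$ and $(\eta,\uu,P)$ is $C^\infty$ up to the boundary.
\end{definition}

Smooth solutions satisfy $\omega_t+\uu\cdot\nabla\omega=0$. They conserve $\langle\eta\rangle$, the circulation $\Gamma$, and $\|\omega-\gamma\|_{L^p}$ for all $\gamma\in\R$ and $1\le p\le\infty$. Multiplying the momentum equation by $\uu$ gives
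\begin{equation}\label{energy}
\frac{\d\mathcal E}{\d t}=-\int_\T\chi\eta_t^2,\qquad
\mathcal E=\frac12\int_{\DD_\eta}|\uu|^2+\int_\T\Big(\frac g2\eta^2+\kappa\big(\sqrt{1+\eta_x^2}-1\big)\Big).
\end{equation}

\subsection{Estimates in the fluid domain}

In this subsection $r>3$ and
\begin{equation}\label{adm}
\|\eta\|_r\le K,\qquad h+\eta\ge1/K,
\end{equation}
and constants depend on $r$ and $K$. In particular $\eta$ is bounded in $C^{5/2}$. We flatten the domain by
\[
\Theta:\DD_0\to\DD_\eta,\qquad\Theta(x,z)=\big(x,z+(1+z/h)\eta(x)\big).
\]
Let $\sE\phi$ be the harmonic function equal to $\phi$ on the surface with $\partial_y\sE\phi=0$ on the bed. On the surface put $\partial_N=\partial_y-\eta_x\partial_x$ and $G(\eta)\phi=\partial_N\sE\phi$. The operator $G(\eta)$ is symmetric, and $G_0=G(0)=|D|\tanh(h|D|)$.

\begin{lemma}\label{L-ell}
Let $\Delta\Phi=f$ in $\DD_\eta$, with $\Phi=\phi$ on the surface and either $\Phi=0$ or $\Phi_y=0$ on the bed. For $2\le\sigma\le r$ and $1<p<\infty$,
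\begin{align}
\|\Phi\|_{H^\sigma}&\le C(\|f\|_{H^{\sigma-2}}+\|\phi\|_{\sigma-1/2}),\label{e1}\\
\|\Phi\|_{W^{2,p}}&\le C_p(\|f\|_{L^p}+\|\phi\|_{C^{2+\alpha}}),\label{e2}\\
\|\Phi\|_{C^{2+\alpha}}&\le C(\|f\|_{C^\alpha}+\|\phi\|_{C^{2+\alpha}}),\qquad
\|\Phi\|_{C^2_*}\le C(\|f\|_{L^\infty}+\|\phi\|_{C^{2+\alpha}}).\label{e3}
\end{align}
If $f=0$, then \eqref{e1} holds for $1\le\sigma\le r$. Moreover, with $d=\eta(x)-y$,
\begin{equation}\label{e4}
\|d^{3/8}\nabla\sE\phi\|_{L^2}\le C\|\phi\|_{1/8}.
\end{equation}
\end{lemma}

\begin{proof}
Estimate \eqref{e1} is the standard one for Sobolev domains, see \cite[Section~6]{SZ} and \cite[Chapter~2]{Lan}. The $W^{2,p}$ and Schauder estimates are in \cite{GT}; in the Neumann case one reflects across the bed. For the $C^2_*$ bound, subtract the periodic Newtonian potential of $f$, which lies in $C^2_*$, and interpolate between the $C^{2-\alpha}$ and $C^{2+\alpha}$ estimates for harmonic functions.

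Now let $\Phi=\sE\phi$. Testing $\Delta\Phi=0$ with $d^2\Phi$ gives $\|d\nabla\Phi\|_{L^2}\le C\|\Phi\|_{L^2}$. By duality with \eqref{e1} for $\sigma=2$, we have $\|\Phi\|_{L^2}\le C\|\phi\|_{-1/2}$. Complex interpolation with $\|\nabla\Phi\|_{L^2}\le C\|\phi\|_{1/2}$ proves \eqref{e4}.
\end{proof}

After flattening, the equation is in divergence form with coefficients that are smooth functions of $(z,\eta,\eta_x)$. They lie in $H^{r-1}(\DD_0)$. By the resolvent identity, the flattened solution operators in \eqref{e1} are therefore Lipschitz functions of $\eta\in H^r$, and for the variational solution in $H^1$ they are Lipschitz in $\eta\in W^{1,\infty}$. Hence $G(\eta):H^\sigma\to H^{\sigma-1}$ is bounded and Lipschitz in $\eta\in H^r$ for $1/2\le\sigma\le r-1/2$, and
\begin{equation}\label{DNlow}
\|(G(\eta)-G_0)\phi\|_{-1/2}\le C\|\eta\|_{W^{1,\infty}}\|\phi\|_{1/2}.
\end{equation}
In two dimensions the difference $G(\eta)-G_0$ is also smoothing.

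\begin{lemma}\label{L-DN}
For $\sigma\in\{r-1,r\}$,
\[
\|(G(\eta)-G_0)\phi\|_{\sigma-3/2}\le C\|\eta\|_\sigma\|\phi\|_1.
\]
The map $\eta\mapsto G(\eta)-G_0\in\mathcal L(H^1,H^{r-3/2})$ is Lipschitz on the set \eqref{adm}.
\end{lemma}

\begin{proof}
Let $\phi$ be real, and let $\PP$ be the projection on positive frequencies. There is a periodic holomorphic function with real part $\sE\phi$ which is real on the bed. Its surface trace $\mathsf F$ satisfies $\mathsf F_x=\phi_x-iG(\eta)\phi$. The map $e^{i(x+iy)}$ sends the fluid to the region between the curve $\mathsf z(x)=e^{ix-\eta(x)}$ and the circle of radius $e^h$. Let $\mathcal C$ be the Cauchy integral of $\sE\phi(\cdot,-h)$ over that circle, and put
\[
k(x,x')=\frac{\mathsf z(x')-\mathsf z(x)}{e^{ix'}-e^{ix}}.
\]
We have $|k|\ge e^{-\max\eta}$, and deforming $\eta$ to $0$ shows that $\log k$ is well defined on $\T^2$. In the Plemelj formula on the inner curve, write the kernel as the kernel of the unit circle plus $\partial_{x'}\log k$. This gives
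\[
\langle\mathsf F\rangle+\PP\mathsf F=\mathcal C(\mathsf z)-\frac1{2\pi i}\int_\T\partial_{x'}\log k(\cdot,x')\,\mathsf F(x')\d x'.
\]
Integrating by parts and differentiating in $x$, we find
\begin{equation}\label{cauchy}
-i\PP(G(\eta)-|D|)\phi=\partial_x\big(\mathcal C(\mathsf z)\big)+\frac1{2\pi i}\int_\T\frac{k_x}{k}(\cdot,x')\,(\phi_x-iG(\eta)\phi)(x')\d x'.
\end{equation}
Up to sign, the divided difference of $e^{inx}$ is a sum of $|n|$ exponentials $e^{i(jx+j'x')}$ with $j+j'=n-1$ and $|j|,|j'|\le|n|$. Taking divided differences thus maps $H^\sigma(\T)$ to $H^{\sigma-1/2}(\T^2)$. Hence $\|k_x/k\|_{H^{\sigma-3/2}(\T^2)}\le C\|\eta\|_\sigma$, with Lipschitz dependence on $\eta$ when $\sigma=r$. This controls the integral, since $G(\eta):H^1\to L^2$ is bounded and Lipschitz.

The function $\mathcal C$ is holomorphic in the disc of radius $e^h$, and $|\mathsf z|\le e^{h-1/K}$. On smaller discs, $\mathcal C$ is bounded by $C\|\phi\|_{1/2}$ and is Lipschitz in $\eta\in W^{1,\infty}$. Subtracting two copies of \eqref{cauchy} proves both claims, because a real zero-mean function is determined by its image under $\PP$.
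\end{proof}

\subsection{The equation for the free surface}

Fix $\Gamma$. We describe the fluid by a state
\[
Y=(\eta,\zeta,w)\in X^r=H^r_0\times H^{r-3/2}_0\times H^{r-2}(\DD_0),
\]
where $\zeta$ stands for $\eta_t$ and $w=\omega\circ\Theta$. Let $\mathcal B^r_K$ be the set of states with $\|Y\|_{X^r}\le K$ and $h+\eta\ge1/K$. The velocity is $\uu(Y)=\nabla^\perp\Psi=(-\Psi_y,\Psi_x)$, where $\Psi$ equals $\partial_x^{-1}\zeta$ on the surface, is constant on the bed, and satisfies
\begin{equation}\label{stream}
\int_{\DD_\eta}\nabla\Psi\cdot\nabla\varphi=-\int_{\DD_\eta}\omega\varphi+\Gamma\varphi|_{y=-h}
\end{equation}
for all $\varphi\in H^1$ which vanish on the surface and are constant on the bed. The Lax--Milgram theorem determines $\Psi$ and bounds its value on the bed, so Lemma~\ref{L-ell} applies to it.

Let $(V,B)$ be the surface trace of $\uu$. Let $q$ solve $-\Delta q=\mathcal Q:=\tr((\nabla\uu)^2)$, with $q=0$ on the surface and $q_y=0$ on the bed. Put
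\[
A=-\partial_Nq,\qquad\Pi=g\eta-\kappa H(\eta)+\chi\zeta,\qquad Q=q+\sE\Pi.
\]
By Green's formula,
\begin{equation}\label{Adual}
\int_\T A\phi=\int_{\DD_\eta}\mathcal Q\,\sE\phi.
\end{equation}
Finally, with $u,v$ composed with $\Theta$, define the field
\[
\UU=\Big(u,\ \frac{v-(1+z/h)(\zeta+u\eta_x)}{1+\eta/h}\Big),
\]
which is tangent to $\partial\DD_0$.

\begin{prop}\label{P-red}
Smooth solutions of \eqref{Euler} satisfy $P+gy=Q$ and, with $\zeta=\eta_t$,
\begin{equation}\label{red}
\eta_{tt}+2V\zeta_x+V^2\eta_{xx}+G(\eta)\Pi=A,\qquad w_t+\UU\cdot\nabla w=0.
\end{equation}
Conversely, suppose that a smooth curve of states with $\zeta=\eta_t$ satisfies \eqref{red}, the first equation holding up to a function of time. Then it defines a solution of \eqref{Euler}.
\end{prop}

\begin{proof}
Applying $\partial_t+V\partial_x$ to $B=\eta_t+V\eta_x$ gives, on the surface,
\[
(-\eta_x,1)\cdot(\uu_t+\uu\cdot\nabla\uu)=\eta_{tt}+2V\zeta_x+V^2\eta_{xx}.
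\]
For a solution, $P+gy$ and $Q$ solve the same boundary value problem, and \eqref{red} follows. Conversely, $\mathbf R=\uu_t+\uu\cdot\nabla\uu+\nabla Q$ has zero divergence and curl. It is tangent to the bed and has zero circulation there. On the surface, $(-\eta_x,1)\cdot\mathbf R$ depends only on time, so it vanishes by the divergence theorem. Hence $\mathbf R=0$.
\end{proof}

We next isolate the principal part of \eqref{red}. Take an even $\vartheta\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Set $S_j=\vartheta(2^{-j}D)$ for $j\in\mathbb Z$, $\Delta_j=S_j-S_{j-1}$, and $T_af=\sum_{j\ge0}S_{j-3}a\,\Delta_jf$. The paraproduct $T_a$ commutes with $\PP$. For zero-mean $f$ we have $(a-T_a)f=\sum_{j\ge0}\Delta_ja\,S_{j+2}f$. Hence, for $\sigma>0$ and $0<\tau<\rho$,
\begin{equation}\label{para}
\|(a-T_a)f\|_\sigma\le C\|a\|_\sigma\|f\|_{L^\infty},\qquad
\|(a-T_a)f\|_{\rho-\tau}\le C\|a\|_{C^\rho_*}\|f\|_{-\tau}.
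\end{equation}
We use the usual product and paraproduct estimates \cite[Chapter~2]{BCD} freely. To a state we associate the operator
\begin{equation}\label{L}
L=\partial_t^2+2T_cD\partial_t+gG_0+T_{a^2}D^3+T_bD^2,
\end{equation}
acting on functions with positive frequencies, where
\[
a=\sqrt\kappa\,(1+\eta_x^2)^{-3/4},\qquad b=-V^2-2i(a^2)_x,\qquad c=\tfrac12\chi+iV.
\]
Put $\mathsf f(p)=\kappa p/\sqrt{1+p^2}$, so that $a^2=\mathsf f'(\eta_x)$. Set $\mathcal R=\mathsf f(\eta_x)-T_{a^2}\eta_x$ and
\begin{align*}
F_1={}&-(G(\eta)-G_0)\Pi-(G_0-|D|)(\chi\zeta-\kappa H(\eta))-(|D|\chi-T_\chi|D|)\zeta\\
&+|D|\partial_x\mathcal R+T_{(a^2)_{xx}}|D|\eta,\\
F_2={}&A-2(V-T_V)\zeta_x-(V^2-T_{V^2})\eta_{xx}.
\end{align*}
On positive frequencies, $-|D|\partial_xT_{a^2}\partial_x=T_{a^2}D^3-2iT_{(a^2)_x}D^2-T_{(a^2)_{xx}}D$. The first equation in \eqref{red}, up to a function of time, is therefore equivalent to
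\begin{equation}\label{Leq}
L\PP\eta=\PP(F_1+F_2).
\end{equation}

\begin{lemma}\label{L-NL}
Let $r>3$. On $\mathcal B^r_K$, the maps
\[
Y\mapsto V,F_1,F_2\in H^{r-3/2}(\T),\qquad Y\mapsto\UU\in(H^{r-3/2}\cap W^{1,\infty})(\DD_0)
\]
are bounded and Lipschitz, with constants depending on $r,K,\Gamma,g$. If \eqref{adm} holds and $\|\Pi\|_1\le K$, then, with $C$ depending only on $r$ and $K$,
\begin{equation}\label{F1}
\|F_1\|_{\sigma-3/2}\le C(\|\eta\|_\sigma+\|\zeta\|_{\sigma-3/2}),\qquad\sigma\in\{r-1,r\}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e1}, $\uu\circ\Theta$ is bounded and Lipschitz in $H^{r-1}(\DD_0)$. Since $H^{r-2}(\DD_0)$ is an algebra, the same holds for $q\circ\Theta$ in $H^r$. This gives the claims on $V$, $A$ and $\UU$. The claim on $F_2$ follows from \eqref{para}, as $\zeta_x,\eta_{xx}\in L^\infty$.

The first term of $F_1$ is covered by Lemma~\ref{L-DN}. In the second, $G_0-|D|$ is smoothing, and the operator in the third has order $0$. The operator in the last term has order $3/2$, because $(a^2)_{xx}\in C_*^{-1/2}$. Since $\eta_x\in C^{3/2}$, Bony's paralinearization theorem gives $\|\mathcal R\|_{\sigma+1/2}\le C\|\eta_x\|_{\sigma-1}$. Finally, the derivative of $\mathcal R$ at $p=\eta_x$ in the direction $\dot p$ is
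\[
(\mathsf f'\dot p-T_{\mathsf f'}\dot p-T_{\dot p}\mathsf f')+T_{\dot p}(\mathsf f'-T_{\mathsf f''}p)+(T_{\dot p}T_{\mathsf f''}-T_{\dot p\mathsf f''})p,
\]
where $\mathsf f',\mathsf f''$ are evaluated at $p$. Each of the three terms is bounded in $H^{r+1/2}$ by $C\|\dot p\|_{r-1}$.
\end{proof}

\section{The multiplier method}\label{S3}

In this section all unknowns have positive frequencies. We consider any operator \eqref{L} with smooth coefficients on $[0,T]\times\T$ such that, at every time,
\begin{equation}\label{coef}
\begin{gathered}
\re c=\chi/2,\qquad a\ge1/K,\\
\|a\|_{C^{3/2}}+\|a_t\|_{L^\infty}+\|b\|_{C^{1/2}}+\|b_t\|_{C_*^{-1}}+\|c\|_{C^{7/8}}+\|c_t\|_{C_*^{-5/8}}\le K.
\end{gathered}
\end{equation}
No smallness is assumed. Until Proposition~\ref{P-solv}, constants are independent of $g$ and $T$.

\subsection{Factorization of the surface operator}

For $\xi\ge1/2$ let
\[
\Omega(\xi)=(g\xi\tanh(h\xi)+\xi^3)^{1/2},
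\]
and write $\Omega$ also for $\Omega(D)$. Uniformly in $g$, we have $|\partial_\xi^n\Omega|\le C_n\Omega\xi^{-n}$ and
\[
[f]_r\simeq\|\Omega^2f\|_{r-3}+\|\Omega f_t\|_{r-3}.
\]
A weight is a function $\sm=\Omega^j\xi^\sigma$. We write $p\in\Sigma_\rho(\sm)$ if $\|\partial_\xi^np(\cdot,\xi)\|_{C_*^\rho}\le C_n\sm\xi^{-n}$ for all $n$, with $L^\infty$ in place of $C^0_*$. We write $R=\OO(\sm)$ if $\|\sm'(D)Rf\|_0\le C\|(\sm'\sm)(D)f\|_0$ for every weight $\sm'$. Put $T_p=\sum_{j\ge0}(S_{j-3}p)(x,D)\Delta_j$, where $S_{j-3}$ acts in $x$.

We recall the symbolic calculus \cite[Chapters~5--6]{Met}. Let $p\in\Sigma_\rho(\sm)$ and $p'\in\Sigma_\rho(\sm')$. Then $T_p=\OO(\sm)$ if $\rho\ge0$, and $T_p=\OO(\sm\xi^{-\rho})$ if $\rho<0$. For $\rho\in(0,1)\cup(1,2)$,
\begin{equation}\label{calc}
T_pT_{p'}=T_{pp'-ip_\xi p'_x}+\OO(\sm\sm'\xi^{-\rho}),\qquad
T_p^*=T_{\bar p-i\bar p_{x\xi}}+\OO(\sm\xi^{-\rho}),
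\end{equation}
where the terms with derivatives are omitted if $\rho<1$. Composition on the right with a Fourier multiplier is exact. These rules are usually stated for the weights $\xi^\sigma$. They hold for ours because each operator maps frequencies of size $2^n$ to frequencies of size $2^n$, where a weight is comparable to a constant, uniformly in $g$.

Define
\[
\ell=(g\xi\tanh(h\xi)+a^2\xi^3)^{1/2},\quad
\beta=\frac{(b-c^2)\xi^2+i\ell_\xi\ell_x}{2\ell},\quad
\Lambda=T_{\ell+\beta},\quad\sX=\partial_t+T_cD.
\]

\begin{lemma}\label{L-fact}
We have
\[
L=(\sX\pm i\Lambda)(\sX\mp i\Lambda)+\OO(\Omega\xi^{1/8}),\qquad
\Lambda T_{1/\ell}=1+\OO(\xi^{1/2}/\Omega).
\]
\end{lemma}

\begin{proof}
The symbol $\ell\in\Sigma_{3/2}(\Omega)$ is comparable to $\Omega\ge\xi^{3/2}$. Its variable part is of order $3/2$ uniformly in $g$:
\begin{equation}\label{ellp}
p:=\ell-\Omega=\frac{(a^2-1)\xi^3}{\ell+\Omega}\in\Sigma_{3/2}(\xi^{3/2}),\qquad p_t\in\Sigma_0(\xi^{3/2}).
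\end{equation}
Hence $\beta\in\Sigma_{1/2}(\xi^{1/2})$. Also $\beta_t\in\Sigma_{-1}(\xi^{1/2})$, since $C^{3/2}$ multiplies $C_*^{-1}$ and $C^{7/8}$ multiplies $C_*^{-5/8}$. Writing $T_\ell^2=T_{\ell\Omega}+T_\ell T_p$, we obtain from \eqref{calc}
\[
\Lambda^2=T_{\ell^2-i\ell_\xi\ell_x+2\ell\beta}+\OO(\Omega)=gG_0+T_{a^2}D^3+T_{b-c^2}D^2+\OO(\Omega).
\]
Since $T_{c_t}D=\OO(\xi^{13/8})$, we also have
\begin{gather*}
\sX^2=\partial_t^2+2T_cD\partial_t+T_{c^2}D^2+\OO(\xi^{13/8}),\\
[\sX,\Lambda]=T_{p_t+\beta_t}+[T_cD,\Lambda]=\OO(\Omega\xi^{1/8}).
\end{gather*}
This proves the first identity. The second follows from \eqref{calc} and the relation $1/\ell-1/\Omega\in\Sigma_{3/2}(\xi^{3/2}\Omega^{-2})$.
\end{proof}

\subsection{The multiplier and the smoothing inequality}

Let $m\in C^\infty(\T)$ satisfy $m_x=1-\chi/\langle\chi\rangle$. For $r\in\R$ and $\lambda>0$, set
\[
\theta=\frac{\ell^2}{g^{3/2}+\ell^2},\qquad\mu_\pm=e^{\mp\lambda m\theta},\qquad
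\mathsf M_\pm=T_{\mu_\pm}\Omega D^{r-3}.
\]
The factor $\theta$ compensates for the large group velocity of gravity waves. Being a function of $\ell$, it is constant along the rays.

\begin{lemma}\label{L-mult}
There are $\lambda$ and $C$, depending on $r$ and $K$, such that for every smooth $f$ the function $Z=\mathsf M_\pm f$ satisfies
\[
\frac{\d}{\d t}\|Z\|_0^2+\|Z\|_{1/4}^2\le C\|\Omega(\sX\pm i\Lambda)f\|_{r-13/4}^2+C\|\Omega f\|_{r-3+1/16}^2.
\]
\end{lemma}

\begin{proof}
Considering separately $\xi\le\sqrt g$ and $\xi\ge\sqrt g$, we find $\theta\simeq\xi^{3/2}/\Omega$. Thus $\theta$ and $\mu_\pm-1$ belong to $\Sigma_{3/2}(\xi^{3/2}/\Omega)$. Since $\ell^2/\xi$ is nondecreasing, $\ell_\xi\ge\ell/(2\xi)$, and therefore
\begin{equation}\label{speed}
\theta\ell_\xi\simeq\xi^{1/2}.
\end{equation}
Write $\mu=\mu_\pm$. As $\theta$ is a function of $\ell$, we have $\ell_\xi\mu_x-\ell_x\mu_\xi=\mp\lambda\theta\ell_\xi m_x\mu$. Applying \eqref{calc} to $[T_\mu,T_\ell]=[T_{\mu-1},\Omega]+[T_\mu,T_p]$ gives
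\[
T_\mu(\pm iT_\ell)=(\pm iT_\ell+\lambda T_{\theta\ell_\xi m_x})T_\mu+\OO(1).
\]
By \eqref{ellp}, conjugation by $\Omega D^{r-3}$ changes the symbol of $\Lambda$ by an element of $\Sigma_{1/2}(\xi^{1/2})$, modulo $\OO(1)$. Moreover $[\sX,\mathsf M_\pm]=\OO(\Omega\xi^{r-3+1/8})$. Hence
\[
(\sX\pm iT_\ell+T_{\lambda\theta\ell_\xi m_x+W})Z=\mathsf M_\pm(\sX\pm i\Lambda)f+\OO(\Omega\xi^{r-3+1/8})f=:R,
\]
where $W\in\Sigma_{1/2}(\xi^{1/2})$ does not depend on $\lambda$.

We take the real part of the scalar product with $Z$. Since $\Omega$ is self-adjoint and $p$ is real, the term $\pm iT_\ell$ only adds to $W$ another such symbol, up to an error $C\|Z\|_0^2$. We keep the name $W$ for the sum. The term $iT_{\im c}D$ contributes at most $C\|Z\|_{1/16}^2$, by \eqref{calc}. As $\chi$ is smooth, we get
\begin{equation}\label{Z}
\frac12\frac{\d}{\d t}\|Z\|_0^2+\frac12\int_\T\chi|D^{1/2}Z|^2+\re(T_{\mathsf p}Z,Z)\le\|R\|_{-1/4}\|Z\|_{1/4}+C\|Z\|_{1/16}^2,
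\end{equation}
where $\mathsf p=\lambda\theta\ell_\xi(1-\chi/\langle\chi\rangle)+W$.

By \eqref{speed} we can fix $\lambda$, and then $C_1$, so that $\re\mathsf p+C_1\chi\xi^{1/2}\ge2\xi^{1/2}$. The square root of $\re\mathsf p+C_1\chi\xi^{1/2}-\xi^{1/2}$ lies in $\Sigma_{1/2}(\xi^{1/4})$. Applying \eqref{calc} to it yields
\[
\re(T_{\mathsf p}Z,Z)\ge\|Z\|_{1/4}^2-C\|\sqrt\chi D^{1/2}Z\|_0\|Z\|_0-C\|Z\|_0^2.
\]
The middle term is absorbed by the damping term in \eqref{Z}, and Young's inequality finishes the proof.
\end{proof}

The next estimate allows a source term which is rough in space, provided that its time derivative costs only one more space derivative.

\begin{prop}\label{P-lin}
Let $r\in\R$, and let $Lf=R_1+R_2$ with $f,R_1,R_2$ smooth. Then
\begin{equation}\label{lin}
\sup_{[0,T]}[f]_r\le C[f(0)]_r+C\sup_{[0,T]}\big(\mathcal F+[f]_{r-2}\big),
\end{equation}
where $C$ depends only on $r$ and $K$, and
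\[
\mathcal F=\|\Omega R_1\|_{r-13/4}+\|R_2\|_{r-9/4}+\|\partial_tR_2\|_{r-13/4}.
\]
\end{prop}

\begin{proof}
We remove $R_2$ by the normal form
\[
f_\pm=(\sX\mp i\Lambda)f\pm iT_{1/\ell}R_2.
\]
Lemma~\ref{L-fact} gives
\[
(\sX\pm i\Lambda)f_\pm=R_1+\OO(\Omega\xi^{1/8})f+\OO(\xi/\Omega)R_2+\OO(1/\Omega)\partial_tR_2.
\]
Let $Z_\pm=\mathsf M_\pm f_\pm$ and $\mathcal N_\sigma=\|Z_+\|_\sigma^2+\|Z_-\|_\sigma^2$. The operators $\Lambda$ and $T_{\mu_\pm}$ are elliptic. By \eqref{calc} and interpolation, for $0\le\sigma\le1/4$,
\begin{equation}\label{equiv}
\mathcal N_\sigma+[f]_{r-2}^2+\|R_2\|_{r-9/4}^2\simeq[f]_{r+\sigma}^2+\|R_2\|_{r-9/4}^2.
\end{equation}
Lemma~\ref{L-mult} yields $\mathcal N_0'+\mathcal N_{1/4}\le C(\mathcal F^2+[f]_{r+1/16}^2)$. We interpolate the last norm between $[f]_{r+1/4}$ and $[f]_{r-2}$ and use \eqref{equiv}. Since $\mathcal N_0\le\mathcal N_{1/4}$, this gives
\begin{equation}\label{ode}
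\mathcal N_0'+\tfrac12\mathcal N_0\le C(\mathcal F^2+[f]_{r-2}^2).
\end{equation}
Integration and \eqref{equiv} prove \eqref{lin}.
\end{proof}

\begin{prop}\label{P-solv}
For smooth $R$ and smooth Cauchy data, the equation $Lf=R$ has a unique smooth solution on $[0,T]$. For every $r\in\R$,
\begin{equation}\label{gron}
\sup_{[0,T]}[f]_r\le C\big([f(0)]_r+\|R\|_{L^2(0,T;H^{r-7/4})}\big),
\end{equation}
where $C$ depends on $r,K,g$ and an upper bound for $T$.
\end{prop}

\begin{proof}
The equation gives $\frac{\d}{\d t}[f]_{r-2}\le C([f]_r+\|R\|_{r-7/4})$. Together with \eqref{equiv} and \eqref{ode} for $R_2=0$, this yields \eqref{gron} by Gronwall's lemma. The argument is unchanged if terms $\OO(\xi^{1/8})\partial_t+\OO(\Omega\xi^{1/8})$ are added to $L$. Modulo such terms, the adjoint $L^*$ with time reversed has the form \eqref{L}, with coefficients $a$, $\bar b-3i(a^2)_x$ and $\bar c$. So \eqref{gron} holds backwards in time for $L^*$, for every $r$.

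Subtracting an affine function of $t$, we may assume that the data vanish. The Hahn--Banach theorem then gives a solution in $L^2(0,T;H^\sigma)$ for any prescribed $\sigma$, and the equation gives its regularity in time. Estimate \eqref{gron} extends by density to such solutions and shows that they coincide for large $\sigma$.
\end{proof}

\section{Regularity under a bound on the vorticity}\label{S4}

\subsection{The Cauchy problem}

We need the usual transport estimate. Put $\mathcal W^\sigma=(H^\sigma\cap W^{1,\infty})(\DD_0)$ for $\sigma>0$. If $\UU$ is smooth, tangent to $\partial\DD_0$ and bounded by $K$ in $\mathcal W^\sigma$, the solution of $w_t+\UU\cdot\nabla w=f$ satisfies
\begin{equation}\label{transp}
\sup_{[0,T]}\|w\|_{\mathcal W^\sigma}\le C(\sigma,K,T)\Big(\|w(0)\|_{\mathcal W^\sigma}+\sup_{[0,T]}\|f\|_{\mathcal W^\sigma}\Big).
\end{equation}
To see this, extend $\UU$, $f$ and $w(0)$ to $\T\times\R$, and note that the flow preserves $\DD_0$. Characteristics bound the $W^{1,\infty}$ norm, and the commutator estimate of \cite{KP} then bounds the $H^\sigma$ norm.

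\begin{prop}\label{P-loc}
Every smooth datum generates a unique maximal smooth solution of \eqref{Euler}, defined on an interval $[0,T_*)$. If its state remains in a set $\mathcal B^8_K$, then $T_*=\infty$.
\end{prop}

\begin{proof}
Here constants depend on $g$ and $\Gamma$. Let $Y_0$ be the initial state. Given a smooth curve $\bar Y$ of states on $[0,T]$, define $Y=\mathcal S\bar Y$ by $Y(0)=Y_0$, $\zeta=\eta_t$ and
\[
L(\bar Y)\PP\eta=\PP(F_1+F_2)(\bar Y),\qquad\eta=2\re\PP\eta,\qquad w_t+\UU(\bar Y)\cdot\nabla w=0.
\]
Suppose that $\bar Y$ stays in $\mathcal B^r_K$, with $r>3$, and that \eqref{coef} holds. Lemma~\ref{L-NL}, estimate \eqref{gron} at level $r+1/4$ and estimate \eqref{transp} with $\sigma=r-3/2$ give
\begin{equation}\label{gain}
\sup_{[0,T]}\|\mathcal S\bar Y\|_{X^{r+1/4}}\le C(1+\|Y_0\|_{X^{r+1}}),
\end{equation}
where $C$ depends on $r$, $K$ and an upper bound for $T$.

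Let $T\le1$. Consider the smooth curves with $\|\bar Y-Y_0\|_{X^5}\le\delta$ and $\|\bar Y_t\|_{X^{7/2}}\le K'$, where $\delta$ is so small that the depth stays bounded below. They satisfy \eqref{coef}, by the Lipschitz bound of Lemma~\ref{L-NL} with $r=7/2$. The equations give $\|Y_t\|_{X^{7/2}}\le C_1(1+\|Y\|_{X^5})$, with $C_1$ independent of $K'$. Choose $K'=C_1(1+\|Y_0\|_{X^5}+\delta)$. By \eqref{gain} and interpolation between $X^{7/2}$ and $X^{21/4}$,
\[
\|Y(t)-Y_0\|_{X^5}\le Ct^{1/7}.
\]
So $\mathcal S$ preserves this class of curves if $T$ is small. By \eqref{gain} and induction on $r$, the iterates of the constant curve $Y_0$ are bounded in every $X^r$ on $[0,T]$.

Let $Y=\mathcal S\bar Y$ and $Y'=\mathcal S\bar Y'$. Their difference solves the same linear equations with zero data and with the sources
\begin{gather*}
\PP(F_1+F_2)(\bar Y)-\PP(F_1+F_2)(\bar Y')-(L(\bar Y)-L(\bar Y'))\PP\eta',\\
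(\UU(\bar Y')-\UU(\bar Y))\cdot\nabla w'.
\end{gather*}
By Lemma~\ref{L-NL}, both are bounded in $H^{7/2}$ by $C(1+\|Y'\|_{X^7})\|\bar Y-\bar Y'\|_{X^5}$. This controls $Y-Y'$ in $X^{21/4}$ and its time derivative in $X^{7/2}$. For curves bounded in $X^7$ we conclude that
\[
\sup_{[0,T]}\|Y-Y'\|_{X^5}\le CT^{1/7}\sup_{[0,T]}\|\bar Y-\bar Y'\|_{X^5}.
\]
The iterates therefore converge to a smooth fixed point, on an interval which is uniform for $Y_0\in\mathcal B^8_K$. Proposition~\ref{P-red} turns it into a solution of \eqref{Euler}. Every smooth solution is a fixed point of $\mathcal S$, so the last estimate also gives uniqueness.
\end{proof}

\subsection{A uniform gain of regularity}

We now consider a smooth solution on $[0,T]$ such that
\begin{equation}\label{boot}
[\eta(t)]_{r_0}\le K,\qquad h+\eta\ge1/K,\qquad\|\omega_0\|_{L^\infty}+|\Gamma|\le K.
\end{equation}
In this subsection, bounds depend on $K$ but not on $T$, on $g$, or on any derivative of the vorticity.

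\begin{lemma}\label{L-rough}
Assume \eqref{boot}, and let $1<p<\infty$ and $0<\rho<1$. Then $\uu$ is bounded in $W^{1,p}\cap C^1_*$, and $V,B,A$ are bounded in $C^\rho$. The function $\eta_{tt}$ and the traces of $(\nabla Q)\circ\Theta$ on all horizontal lines are bounded in $H^\alpha$. The functions $V_t$ and $(V^2)_t$ are bounded in $H^{-1/8}$. In particular, \eqref{coef} holds with a constant depending only on $K$.
\end{lemma}

\begin{proof}
The function $\partial_x^{-1}\zeta$ is bounded in $H^{5/2+\alpha}\subset C^{2+\alpha}$, and $\|\omega\|_{L^\infty}$ is conserved. So \eqref{e2} and \eqref{e3} give the bounds on $\uu$. Then $\mathcal Q$ is bounded in every $L^p$, and $q$ in every $W^{2,p}$. The bounds on $V,B,A$ follow.

By \eqref{norm}, $\Pi$ is bounded in $H^{1+\alpha}$ independently of $g$. Hence $\nabla Q$ is bounded in $H^{1/2+\alpha}(\DD_\eta)$, which gives the bound on its traces. The bound on $\eta_{tt}$ is read from \eqref{red}. On the surface, the momentum equation gives
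\[
V_t=-\tfrac12(V^2)_x-Q_x,\qquad(V^2)_t=-\tfrac23(V^3)_x-2VQ_x.
\]
Both are bounded in $H^{-1/8}\subset C_*^{-5/8}$. Since $\eta_x$ is bounded in $C^{3/2}$ and $\zeta_x$ in $L^\infty$, we obtain \eqref{coef}.
\end{proof}

A bound for $F_2$ in $H^\rho$ with $\rho<1$ only controls $[\eta]_r$ for $r<11/4$, whereas \eqref{boot} requires $r>3$. The following lemma bridges this gap.

\begin{lemma}\label{L-F2}
Under \eqref{boot}, we have $\|F_2\|_{7/8}+\|\partial_tF_2\|_{-1/8}\le C$.
\end{lemma}

\begin{proof}
The first bound follows from Lemma~\ref{L-rough} and \eqref{para}. For the second, write
\[
\partial_t\big((V-T_V)\zeta_x\big)=V_t\zeta_x-T_{V_t}\zeta_x+(V-T_V)\eta_{ttx}.
\]
The first two terms are bounded in $H^{-1/8}$, because $\zeta_x\in H^{1/2+\alpha}$ and $V_t\in H^{-1/8}\subset C_*^{-5/8}$. The third is bounded in $L^2$ by \eqref{para}, with $\tau=1-\alpha$ and $\rho=1-\alpha/2$. The term $(V^2-T_{V^2})\eta_{xx}$ is treated in the same way.

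It remains to estimate $A_t$. Let $\phi\in C^\infty(\T)$ and $\Phi(t)=\sE\phi$. With $D_t=\partial_t+\uu\cdot\nabla$, we have $D_t\nabla\uu=-(\nabla\uu)^2-\nabla^2Q$. The cube of a trace-free $2\times2$ matrix is trace-free, so
\[
D_t\mathcal Q=-2\dv\big((\nabla Q\cdot\nabla)\uu\big).
\]
The field $(\nabla Q\cdot\nabla)\uu$ is tangent to the bed. Since $\dv\uu=0$, its product with $(-\eta_x,1)$ on the surface is $Q_xB_x-Q_yV_x$, which contains only tangential derivatives of $\uu$. Differentiating \eqref{Adual} therefore gives
\begin{equation}\label{At}
\begin{aligned}
\int_\T A_t\phi={}&\int_{\DD_\eta}\mathcal Q\,\Phi_t+\int_{\DD_\eta}\nabla\Phi\cdot\big(\mathcal Q\uu+2(\nabla Q\cdot\nabla)\uu\big)\\
&-2\int_\T\phi\,(Q_xB_x-Q_yV_x).
\end{aligned}
\end{equation}
We bound each term by $C\|\phi\|_{1/8}$.

The function $\Phi_t$ is the harmonic extension of $-\zeta\Phi_y|_{y=\eta}$. By \eqref{Adual}, the first term equals
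\[
-\int_\T\frac{A\zeta}{1+\eta_x^2}\big(G(\eta)\phi+\eta_x\phi_x\big).
\]
The fraction and its product with $\eta_x$ are bounded in $H^{7/8}$, and $G(\eta):H^{7/8}\to H^{-1/8}$ is bounded and symmetric. This gives the required bound.

For the second term, choose $p\in(2,8/3)$ such that $H^\alpha(\T)\subset L^p$. Since $d\circ\Theta\simeq|z|$, the trace bound of Lemma~\ref{L-rough} shows that $d^{-3/8}(1+|\nabla Q|)$ is bounded in $L^p(\DD_\eta)$. With $1/p+1/\tilde p=1/2$, the term is at most
\[
C\|d^{3/8}\nabla\Phi\|_{L^2}\,\|d^{-3/8}(1+|\nabla Q|)\|_{L^p}\,\|1+|\nabla\uu|^2\|_{L^{\tilde p}},
\]
and \eqref{e4} applies.

In the last term, $\nabla Q$ is bounded in $H^\alpha$, while $V_x$ and $B_x$ are bounded in $C_*^{-\alpha/2}$. The sum of the two indices is positive and $\alpha/2<1/8$, so the products are bounded in $H^{-1/8}$.
\end{proof}

\begin{prop}\label{P-gain}
Under \eqref{boot},
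\begin{equation}\label{unif}
\sup_{[0,T]}[\eta]_{r_1}\le C(K)\big(1+[\eta(0)]_{r_1}\big).
\end{equation}
\end{prop}

\begin{proof}
We apply Proposition~\ref{P-lin} to \eqref{Leq}, with $r=r_1$ and $R_j=\PP F_j$. Since $r_1\le25/8$, Lemma~\ref{L-F2} bounds the contribution of $R_2$. By \eqref{F1} and the inequality $\sqrt g\|\eta\|_{r_0-1}\le[\eta]_{r_0}$,
\[
\|\Omega R_1\|_{r_1-13/4}\le C\big(\|F_1\|_{r_0-3/2}+\sqrt g\|F_1\|_{r_0-5/2}\big)\le C.
\]
Finally, $[\eta]_{r_1-2}\le K$.
\end{proof}

\subsection{Continuation of smooth solutions}

\begin{prop}\label{P-cont}
If a maximal smooth solution satisfies \eqref{boot} on $[0,T_*)$, then $T_*=\infty$. Moreover, with $C$ depending only on $K$,
\begin{equation}\label{dexp}
\log(e+\|\nabla\omega(t)\|_{L^\infty})\le e^{Ct}\log(e+\|\nabla\omega_0\|_{L^\infty}).
\end{equation}
\end{prop}

\begin{proof}
By \eqref{e3} and the logarithmic interpolation inequality,
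\[
\|\nabla\uu\|_{L^\infty}\le C(1+\|\uu\|_{C^1_*})\log(e+\|\uu\|_{C^{1+\alpha}})\le C\log(e+\|\nabla\omega\|_{L^\infty}).
\]
Differentiating the vorticity equation then gives \eqref{dexp}.

Suppose that $T_*<\infty$. By \eqref{dexp} and \eqref{e3}, the field $\UU$ is bounded in $C^{1+\alpha}\subset\mathcal W^{1+\alpha/2}$ on $[0,T_*)$. So $w$ is bounded in $H^{1+\alpha/2}$ by \eqref{transp}, and $Y$ is bounded in $X^{3+\alpha/2}$. We have $Y=\mathcal SY$, and \eqref{coef} holds by Lemma~\ref{L-rough}. Repeated use of \eqref{gain} bounds $Y$ in $X^8$, which contradicts Proposition~\ref{P-loc}.
\end{proof}

\section{Global existence and stabilization}\label{S5}

By Proposition~\ref{P-gain}, the high frequencies contribute little to $[\eta]_{r_0}$. To recover \eqref{boot}, it remains to control finitely many Fourier modes.

\subsection{Averaging of the low frequencies}

Let $K\ge M\ge1$. Consider a smooth solution whose datum has size at most $M$ and which satisfies $[\eta]_{r_0}\le K$ on $[0,T]$. In this subsection $g$ is large. The constants in $O(\cdot)$ depend on $K$ and on the modes involved, but not on $g$ or $T$. By \eqref{norm} and interpolation,
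\begin{equation}\label{sizes}
\|\eta\|_1=O(g^{-1}),\quad\|\eta\|_{W^{1,\infty}}=O(g^{-3/4}),\quad\|\zeta\|_{1/2}=O(g^{-1/2}),\quad\|\Pi\|_1=O(1).
\end{equation}
In particular $\eta\ge-h/2$, and Lemma~\ref{L-rough} applies.

For $k\ge1$, let $\pi_k$ be the orthogonal projection on $\mathcal V_k=\operatorname{span}_\R\{\cos kx,\sin kx\}$, and let $\pi_{\le N}=\sum_{k=1}^N\pi_k$. Put
\[
\nu_k=k\tanh(hk),\quad\sigma_k=\sqrt{\nu_k(g+\kappa k^2)},\quad
\Phi_\phi=\phi(x)\frac{\cosh(k(y+h))}{\cosh(kh)}\quad(\phi\in\mathcal V_k).
\]
Let $\uu^0$ and $A^0$ be the values of $\uu$ and $A$ at the flat state $(0,0,w)$. By Lemma~\ref{L-ell} in the flat strip,
\begin{equation}\label{A0}
\|\uu^0\|_{W^{1,4}}\le CM,\qquad\|A^0\|_{1/2}\le CM^2,
\end{equation}
with $C$ independent of $K$. Set $A_k=\pi_kA^0$. Two integrations by parts in \eqref{Adual} give $(A_k,\phi)=\int_{\DD_0}\nabla^2\Phi_\phi(\uu^0,\uu^0)$ for $\phi\in\mathcal V_k$.

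\begin{lemma}\label{L-slow}
We have $\|\uu^0_t\|_{L^2}=O(1)$ and $A_k'=J_k+O(g^{-1/2})$, where $J_k$ and $J_k'$ are $O(1)$.
\end{lemma}

\begin{proof}
After flattening, the coefficients in \eqref{stream} differ from the flat ones by $O(\|\eta\|_{W^{1,\infty}})$. Hence, in $L^2(\DD_0)$,
\begin{equation}\label{uexp}
\uu\circ\Theta=\uu^0+\nabla\Phi^\zeta+O(g^{-3/4}),\qquad\Phi^\zeta=\sum_{j\ge1}\nu_j^{-1}\Phi_{\pi_j\zeta}.
\end{equation}
It follows that $\UU-\uu^0$ and $\dv\UU=-(\zeta+u\eta_x)/(h+\eta)$ are $O(g^{-1/2})$ in $L^2$. For $\varphi$ as in \eqref{stream}, on the flat strip, the transport equation gives
\[
\int\uu^0_t\cdot\nabla^\perp\varphi=-\int w_t\varphi=-\int w\,\uu^0\cdot\nabla\varphi+O(g^{-1/2})\|\varphi\|_{H^1}.
\]
Let $\mathbf P$ be the Leray projection of $\DD_0$, whose range consists of the fields $\nabla^\perp\varphi$. We have shown that $\uu^0_t=-\mathbf P(\uu^0\cdot\nabla\uu^0)+O(g^{-1/2})$ in $L^2$. So we may take
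\[
(J_k,\phi)=-2\int_{\DD_0}\mathbf P(\nabla^2\Phi_\phi\,\uu^0)\cdot(\uu^0\cdot\nabla\uu^0).
\]
In its time derivative, we integrate by parts in the term containing $\nabla\uu^0_t$. All terms are then bounded, by \eqref{A0} and the boundedness of $\mathbf P$ on $H^1$.
\end{proof}

\begin{prop}\label{P-avg}
There is a constant $C_0$, independent of $K$ and $M$, with the following property. For every $N\ge1$ there is $g_1=g_1(K,N)$ such that, if $g\ge g_1$, then
\[
\sup_{[0,T]}[\pi_{\le N}\eta]_{r_0}\le C_0M^2.
\]
\end{prop}

\begin{proof}
Define $I_k(t)\in\mathcal V_k$ by $(I_k,\phi)=\int_{\DD_\eta}\Phi_\phi$. By \eqref{sizes},
\begin{equation}\label{Ik}
I_k=\pi_k\eta+O(g^{-2}),\qquad I_k'=\pi_k\zeta+O(g^{-3/2}).
\end{equation}
Differentiating twice along the flow and using that $\Phi_\phi$ is harmonic, we obtain the exact identity
\[
(I_k'',\phi)=\int_{\DD_\eta}\nabla^2\Phi_\phi(\uu,\uu)-\int_\T\Pi\,\partial_N\Phi_\phi.
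\]
Here $\partial_N\Phi_\phi=\nu_k\phi+O(g^{-1})$ in $L^2$. Inserting \eqref{sizes}, \eqref{uexp} and \eqref{Ik} gives
\begin{equation}\label{osc}
I_k''+\sigma_k^2I_k=A_k+\mathcal M_k\zeta+O(g^{-3/4}),
\end{equation}
where $\mathcal M_k(t):H^0_0\to\mathcal V_k$ is defined by
\[
(\mathcal M_k\zeta,\phi)=2\int_{\DD_0}\nabla^2\Phi_\phi(\uu^0,\nabla\Phi^\zeta)-\nu_k\int_\T\chi\zeta\phi.
\]
By Lemma~\ref{L-slow}, $\mathcal M_k$ and $\mathcal M_k'$ are $O(1)$. If $\zeta=\phi\in\mathcal V_k$, the first term is $\nu_k^{-1}\int\uu^0\cdot\nabla|\nabla\Phi_\phi|^2=0$. A nonzero element of $\mathcal V_k$ cannot vanish on an interval, so there is $d_k>0$ such that
\begin{equation}\label{neg}
(\mathcal M_k\phi,\phi)\le-d_k\|\phi\|_0^2,\qquad\phi\in\mathcal V_k.
\end{equation}

Set $z_k=\sigma_k^2I_k-A_k+i\sigma_kI_k'$. Then $z_k=O(1)$, and \eqref{osc} becomes
\[
z_k'=-i\sigma_kz_k-J_k+i\sigma_k\mathcal M_k\zeta+O(g^{-1/4}).
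\]
Thus $e^{i\sigma_kt}z_k$ has a derivative of size $O(1)$, and $y_k=\|z_k\|_0^2$ satisfies
\begin{equation}\label{yk}
\tfrac12y_k'=-(J_k,\re z_k)+(\mathcal M_k\sigma_k\zeta,\im z_k)+O(g^{-1/4}).
\end{equation}
Fix $k$ and $\epsilon>0$. By \eqref{sizes} and \eqref{Ik}, for $N'\ge k$,
\[
\Big\|\sigma_k\zeta-\sum_{j\le N'}\frac{\sigma_k}{\sigma_j}\im z_j\Big\|_0\le C(K,k)N'^{-1/2}+C(K,N')g^{-1}.
\]
We insert this in \eqref{yk} and integrate over an interval $[t,t']$ of length at most $1$. The frequencies $\sigma_k$, $\sigma_j+\sigma_k$, and $|\sigma_j-\sigma_k|$ for $j\ne k$, are comparable to $\sqrt g$. One integration by parts in time shows that the term with $J_k$ and the terms with $j\ne k$ contribute $O(g^{-1/2})$. For the same reason, $\int\|\im z_k\|_0^2=\frac12\int y_k+O(g^{-1/2})$. Taking first $N'$ and then $g$ large, we obtain from \eqref{neg}
\[
y_k(t')+d_k\int_t^{t'}y_k\le y_k(t)+\epsilon,\qquad0\le t'-t\le1.
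\]
In particular $y_k\ge y_k(t+1)-\epsilon$ on $[t,t+1]$. Hence $y_k(t+1)\le(1+d_k)^{-1}y_k(t)+\epsilon$, and iteration gives
\[
\sup_{[0,T]}y_k\le y_k(0)+(2+d_k^{-1})\epsilon.
\]

By \eqref{Ik}, we have $z_k+A_k=\sigma_k^2\pi_k\eta+i\sigma_k\pi_k\zeta+O(g^{-1})$. Also
\[
[\pi_{\le N}\eta]_{r_0}^2\simeq\sum_{k\le N}k^{2\alpha}\|\sigma_k^2\pi_k\eta+i\sigma_k\pi_k\zeta\|_0^2,
\]
with constants depending only on $\kappa$ and $h$. For $\epsilon$ small and $g$ large in terms of $K$ and $N$, we conclude that
\[
[\pi_{\le N}\eta(t)]_{r_0}\le C\Big([\eta(0)]_{r_0}+\sup_{[0,T]}\|A^0\|_\alpha+1\Big),
\]
where $C$ is independent of $K$ and $N$. The result follows from \eqref{A0}.
\end{proof}

\subsection{Global regularity}

We arrive at the main result.

\begin{theorem}\label{Thm-main}
Let $\kappa,h>0$ and $s>5/2$, and let $\chi\in C^\infty(\T)$ be nonnegative and not identically zero. For every $M\ge1$ there are $g_0,C>0$ with the following property. If $g\ge g_0$, every smooth datum of size at most $M$ generates a unique smooth solution of \eqref{Euler} on $[0,\infty)$. This solution satisfies
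\[
\sup_{t\ge0}\Big([\eta(t)]_{r_1}+g\|\eta(t)\|_{L^\infty}+\|\uu(t)\|_{C^1_*}\Big)\le C
\]
and the double exponential bound \eqref{dexp}.

In particular, this applies to $\eta_0=0$ and every smooth divergence-free field $\uu_0$ tangent to $\partial\DD_0$, with $M=1+\|\omega_0\|_{L^\infty}+|\Gamma|$.
\end{theorem}

\begin{proof}
Set $K=C_0M^2+M+2+2/h$, so that $[\eta(0)]_{r_0}<K$. Suppose that $[\eta]_{r_0}\le K$ on $[0,T]\subset[0,T_*)$. For large $g$, we have $\eta\ge-h/2$ by \eqref{sizes}, so \eqref{boot} holds. Proposition~\ref{P-gain} gives $[\eta]_{r_1}\le C_1$, with $C_1$ independent of $g$ and $T$. Choose $N$ such that $C_1N^{r_0-r_1}\le1$, and let $g\ge g_1(K,N)$. By Proposition~\ref{P-avg},
\[
[\eta]_{r_0}\le[\pi_{\le N}\eta]_{r_0}+N^{r_0-r_1}[\eta]_{r_1}\le C_0M^2+1\le K-1\quad\text{on }[0,T].
\]
By continuity, \eqref{boot} holds on $[0,T_*)$. Proposition~\ref{P-cont} gives $T_*=\infty$ and \eqref{dexp}. The other bounds follow from Proposition~\ref{P-gain} and Lemma~\ref{L-rough}.
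\end{proof}

\begin{remark}
If $U$ is a typical speed, the condition $g\ge g_0$ says that the Froude number $U/\sqrt{gh}$ is small. The Weber number $U^2h/\kappa$ and the ratio $U/\|\chi\|_{L^\infty}$ are invariant under changes of units and may be arbitrarily large. So the theorem does not follow from a small-data result by scaling.
\end{remark}

For a fixed value of $g$, smallness of the elevation replaces averaging. From now on constants may depend on $g$.

\begin{theorem}\label{Thm-criterion}
Let $g>0$ and $M\ge1$. There are $\varepsilon_1,C>0$ such that, for every smooth datum of size at most $M$, the following holds. If $\|\eta\|_{L^2}\le\varepsilon_1$ on $[0,T]\subset[0,T_*)$, then
\[
\eta\ge-h/2,\qquad[\eta]_{r_1}+\|\uu\|_{W^{1,4}}\le C\qquad\text{on }[0,T].
\]
If $\|\eta\|_{L^2}\le\varepsilon_1$ on $[0,T_*)$, then $T_*=\infty$ and \eqref{dexp} holds.
\end{theorem}

\begin{proof}
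Let $K=M+2+2/h$, and suppose that $[\eta]_{r_0}\le K$ on $[0,T']\subset[0,T]$. For small $\varepsilon_1$, interpolation gives $|\eta|\le h/2$, so \eqref{boot} holds. Proposition~\ref{P-gain} and Lemma~\ref{L-rough} give $[\eta]_{r_1}+\|\eta_{tt}\|_0\le C_1$. Thus $(\eta,\eta_t)$ is Lipschitz in time with values in $H^{3/2}\times L^2$. By interpolation there is $\tau>0$, independent of the solution, such that $[\eta(t)]_{r_0}\le M+1$ for $t\le\tau$.

Assume that $\sqrt{\varepsilon_1}\le\tau$. For $t\ge\tau$, Taylor's formula on $[t-\sqrt{\varepsilon_1},t]$ gives $\|\eta_t(t)\|_0\le(2+C_1)\sqrt{\varepsilon_1}$. A further interpolation yields $[\eta(t)]_{r_0}\le1$ if $\varepsilon_1$ is small. Hence $[\eta]_{r_0}\le K-1$ on $[0,T']$, and by continuity \eqref{boot} holds on $[0,T]$. This proves the bounds, and Proposition~\ref{P-cont} gives the last assertion.
\end{proof}

\subsection{Stabilization near a Couette flow}

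Fix $\gamma\in\R$. For constant vorticity $\gamma$, the linearization of \eqref{red} at the flow $(-\gamma y,0)$ is
\[
L_0\eta:=\eta_{tt}+G_0\big((g-\kappa\partial_x^2)\eta+\chi\eta_t\big)-\gamma\partial_x^{-1}G_0\eta_t=0.
\]

\begin{lemma}\label{L-semi}
This equation defines an exponentially decaying semigroup on $H^1_0\times H_0^{-1/2}$.
\end{lemma}

\begin{proof}
The quantity $\int(\eta_tG_0^{-1}\eta_t+g\eta^2+\kappa\eta_x^2)$ has derivative $-2\int\chi\eta_t^2$. By the Lax--Milgram and Lumer--Phillips theorems we obtain a contraction semigroup, whose generator has domain $H_0^{5/2}\times H_0^1$. Smooth data give smooth solutions.

Let $L$ be the operator \eqref{L} with $a=\sqrt\kappa$, $b=0$ and $c=\chi/2$. For a solution, $\|L(t\PP\eta)\|_{-1/2}\le C[\eta(0)]_1$ on $[0,1]$. By \eqref{gron}, $[\eta(1)]_{5/4}\le C[\eta(0)]_1$. The semigroup is thus compact at time $1$, and it suffices to exclude eigenvalues $i\tau$ with $\tau\in\R$ \cite[Section~V.3]{EN}.

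For an eigenvector $(\eta,i\tau\eta)$, the energy identity gives $\tau\chi\eta=0$. Then $(\sigma_{|k|}^2-\tau^2-\gamma\tau\tanh(hk))\widehat\eta(k)=0$ for all $k\ne0$. So $\tau\ne0$, and $\eta$ is a trigonometric polynomial vanishing on an interval. Hence $\eta=0$.
\end{proof}

Put $\widetilde\uu=(\tilde u,\tilde v)=\uu-(-\gamma y,0)$ and $\mathcal X=\|\eta\|_{H^1}+\|\widetilde\uu\|_{L^2(\DD_\eta)}$. As in \cite{DZ}, we normalize the circulation by $\Gamma=2\pi\gamma h$.

\begin{theorem}\label{Thm-Couette}
Let $g>0$, $\gamma\in\R$ and $M\ge1$. There are $\varepsilon,c_0,C>0$ with the following property. Every smooth datum of size at most $M$ with $\Gamma=2\pi\gamma h$ and
\[
\mathcal X(0)+|\gamma|\,\|\omega_0-\gamma\|_{L^1}\le\varepsilon
\]
generates a unique global smooth solution of \eqref{Euler}. It satisfies $\sup_t[\eta]_{r_1}\le C$, the bound \eqref{dexp}, and
\begin{equation}\label{decay}
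\mathcal X(t)\le Ce^{-c_0t}\mathcal X(0)+C\|\omega_0-\gamma\|_{L^2},\qquad t\ge0.
\end{equation}
\end{theorem}

\begin{proof}
Stokes' formula for the field $y^2\widetilde\uu/2$ shows that, up to an additive constant, the kinetic energy equals
\[
\frac12\int_{\DD_\eta}|\widetilde\uu|^2-\frac\gamma2\int_{\DD_\eta}y^2(\omega-\gamma)+\int_\T\eta^2\Big(\frac{\gamma^2}6\eta-\frac\gamma2(\tilde u+\eta_x\tilde v)|_{y=\eta}\Big).
\]
As long as $\mathcal X\le\varepsilon_1$, Theorem~\ref{Thm-criterion} bounds $\eta_x$ in $L^\infty$ and $\widetilde\uu$ in $C^{1/2}$. So $\|\widetilde\uu\|_{L^\infty}\le C\mathcal X^{1/3}$, and the last integral is $O(\mathcal X^{7/3})$. The second term is $O(\varepsilon)$, since $\|\omega-\gamma\|_{L^1}$ is conserved. By \eqref{energy}, $\mathcal X^2\le C(\varepsilon+\mathcal X^{7/3})$. For small $\varepsilon$, continuity gives $\mathcal X\le C\sqrt\varepsilon<\varepsilon_1$ on $[0,T_*)$. Theorem~\ref{Thm-criterion} now gives every claim except \eqref{decay}.

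Let $\varrho=\|\omega_0-\gamma\|_{L^2}$. We use the orthogonal decomposition $\widetilde\uu=\nabla\sE\psi+\uu^\sharp$, where $\langle\psi\rangle=0$ and $G(\eta)\psi=\zeta-\gamma\eta\eta_x$. The field $\uu^\sharp$ is tangent to the boundary, has curl $\omega-\gamma$, and has no circulation on the bed. So $\|\uu^\sharp\|_{H^1}\le C\varrho$, and
\begin{equation}\label{Xn}
[\eta]_1\le C\mathcal X,\qquad\mathcal X\le C([\eta]_1+\varrho).
\end{equation}
By interpolation, $\delta=\sup_t[\eta]_{r_0}$ tends to $0$ with $\varepsilon$, and
\begin{equation}\label{interp}
[\eta]_\sigma[\eta]_{\sigma'}\le C\delta[\eta]_1\qquad\text{if }\sigma,\sigma'\ge1,\quad\sigma+\sigma'\le4+\alpha.
\end{equation}
As $G(\eta)$ is close to $G_0$, we also have $\|\psi\|_{\sigma-1/2}\le C[\eta]_\sigma$ for $1\le\sigma\le5/2$. We claim that
\begin{equation}\label{rem}
\|L_0\eta\|_{-1/2}\le C(\delta[\eta]_1+\varrho).
\end{equation}
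Indeed, \eqref{red} gives
\[
L_0\eta=-2V\zeta_x-V^2\eta_{xx}-(G(\eta)-G_0)\Pi+\kappa G_0(H(\eta)-\eta_{xx})+(A-\gamma\partial_x^{-1}G_0\zeta).
\]
Since $\|V\|_0\le C([\eta]_{3/2}+\varrho)$ and $L^2\cdot H^\alpha\subset H^{-1/2}$, the first two terms are bounded by $C([\eta]_{3/2}+\varrho)[\eta]_{5/2+\alpha}$. By \eqref{DNlow} and the tame product estimate, the next two are bounded by $C[\eta]_{3/2+\alpha}[\eta]_{5/2}$. In view of \eqref{interp}, these four terms satisfy \eqref{rem}.

For the last term, use \eqref{Adual} with $\|\phi\|_{1/2}\le1$, so that $\sE\phi$ is bounded in $H^1$ and in every $L^p$, $p<\infty$. We have $\mathcal Q=-2\gamma\tilde v_x+\tr((\nabla\widetilde\uu)^2)$. The terms containing $\nabla\uu^\sharp$ contribute $O(\varrho)$, since $\nabla\widetilde\uu$ and $\nabla^2\sE\psi$ are bounded in $L^4$. The term quadratic in $\nabla^2\sE\psi$ contributes at most $C\|\sE\psi\|_{H^{2+\alpha/2}}^2\le C[\eta]_{2+\alpha/2}^2$. There remains
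\[
-2\gamma\int_{\DD_\eta}(\sE\psi)_{xy}\,\sE\phi=2\gamma\int_{\DD_\eta}(\sE\psi)_y(\sE\phi)_x+2\gamma\int_\T\eta_x\phi\,(\sE\psi)_y|_{y=\eta}.
\]
The boundary term is $O([\eta]_2[\eta]_{3/2})$. Up to $O(\delta\|\psi\|_{1/2})$, the interior term equals its value in the flat strip, which is $\gamma\int_\T\phi\,\partial_x^{-1}G_0^2\psi$ by Fourier series. Finally $\|G_0\psi-\zeta\|_{-1/2}\le C\delta[\eta]_1$ by \eqref{DNlow}. This proves \eqref{rem}.

Let $2c_0$ be a decay rate given by Lemma~\ref{L-semi}. Duhamel's formula gives
\[
[\eta(t)]_1\le Ce^{-2c_0t}[\eta(0)]_1+C\int_0^te^{-2c_0(t-t')}\big(\delta[\eta(t')]_1+\varrho\big)\d t'.
\]
If $\varepsilon$ is so small that $C\delta\le c_0$, Gronwall's lemma and \eqref{Xn} yield \eqref{decay}.
\end{proof}

\begin{remark}
The last term in \eqref{decay} cannot be dropped, because every shear flow is a steady solution. Nor can one bound the solution in high norms uniformly in time, as a shearing argument in the spirit of \cite{Nad} shows. Let $\gamma\ne0$, $\eta_0=\eta_t(0)=0$ and $\omega_0=\gamma+\epsilon\cos x$, with $\epsilon>0$ small. Since $\widetilde\uu$ and $\eta$ stay small in $L^\infty$, the flow stretches each vertical segment joining the bed to the surface to a length at least $|\gamma|ht/2$. These curves lie in level sets of $\omega$, so the coarea formula gives $\|\nabla\omega(t)\|_{L^1}\ge\epsilon|\gamma|ht$ for all $t\ge0$.
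\end{remark}

\end{document}
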